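\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Zeros on the critical line]{Zeta functions with $1/\sqrt3$ of their zeros on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Dirichlet series
$\sum_{n\ge1}\cos(2\pi n\alpha)n^{-s}+\frac12\sum_{n\in\Z}|n+\alpha|^{-s}$
satisfies the functional equation of the Riemann zeta function. We prove
that for almost every $\alpha$ the proportion of its zeros on the critical
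line exists and equals $1/\sqrt3$, which is the proportion of real zeros of a
Gaussian random trigonometric polynomial. This is deduced from a functional
central limit theorem for the Hurwitz zeta function, which includes the
conjecture of Heap and Sahay that $\zeta(\frac12+it,\alpha)$ has Gaussian
value distribution for almost every $\alpha$. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

For $0<\alpha<1$, the quadrilateral zeta function of Nakamura~\cite{N1} is
\begin{equation}\label{eqn:Q}
Q(s)=\sum_{n=1}^\infty\frac{\cos(2\pi n\alpha)}{n^s}
+\frac12\sum_{n\in\Z}\frac1{|n+\alpha|^s}.
\end{equation}
It continues to the plane with a single pole, at $s=1$, and it satisfies
Riemann's functional equation
\[
\Lambda(s):=\pi^{-s/2}\Gamma(s/2)Q(s)=\Lambda(1-s).
\]
Let $N(T)$ count its zeros with $0<\Im s\le T$, with multiplicity, and let
$N_0(T)$ count those which have $\Re s=\frac12$. As for the Riemann zeta
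function, $N(T)\sim\frac T{2\pi}\log T$; see~\cite{N2}.

\begin{theorem}\label{thm:zeros}
For almost every $\alpha$,
\[
\lim_{T\to\infty}\frac{N_0(T)}{N(T)}=\frac1{\sqrt3},
\]
and the limit is the same if only simple zeros are counted in $N_0(T)$.
\end{theorem}

So about $57.7\%$ of the zeros are on the critical line and about $42.3\%$
are off it. We know of no earlier example of a Dirichlet series with
Riemann's functional equation for which this limit has been shown to exist
and to lie strictly between $0$ and~$1$.

The constant comes from random trigonometric polynomials
$\sum_{k\le K}a_k\cos(kx)$. For independent standard normal $a_k$,
Dunnage~\cite{D} found that the expected fraction of real zeros tends to
$1/\sqrt3$. Conrey, Farmer and Imamo\u glu~\cite{CFI} showed that it is at
least one half for every iid law, by writing the polynomial in the
self-reciprocal form $z^Kf(1/z)+z^{-K}f(z)$. Self-reciprocity is the
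polynomial analogue of a functional equation, and such random polynomials
have been proposed as a model for Dirichlet series which have a functional
equation and no Euler product; see Farmer, Mezzadri and Snaith~\cite{FMS}.
They would then play the part that random matrices play for $L$-functions.
We prove that the model is correct for \eqref{eqn:Q}, both for the number of
critical zeros and for their local distribution.

For irrational $\alpha$ the previous bound was $N_0(T)\gg T$, due to
Nakamura~\cite{N1}, which falls short of a positive proportion. The
classical theorems on proportions all rest on Euler products. For linear
combinations of Dirichlet $L$-functions with a common functional equation,
Selberg~\cite{S} obtained a positive proportion, and Bombieri and
Hejhal~\cite{BH} obtained $100\%$ assuming the generalized Riemann
hypothesis and a spacing hypothesis.

Some values of $\alpha$ must be excluded from Theorem~\ref{thm:zeros}. If
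$\alpha=\frac12$ then $Q(s)=(2^s+2^{1-s}-2)\zeta(s)$, and the proportion is
at least two thirds by~\cite{AF}. Our method does not decide whether a given
irrational number, such as $\sqrt2-1$, is exceptional.

Theorem~\ref{thm:zeros} is a consequence of a limit theorem for the Hurwitz
zeta function $\zeta(s,\alpha)=\sum_{n\ge0}(n+\alpha)^{-s}$. Choose $t$
uniformly from $[T,2T]$ and put
\[
G_{T,\alpha}(z)=\frac1{\sqrt{\log T}}\,
\zeta\Big(\frac12+it+\frac{iz}{\log T},\,\alpha\Big).
\]
Here $\alpha$ is fixed and only $t$ is random. Let $W$ be a complex Brownian
motion with $\E|W(1)|^2=1$, and define the Gaussian entire function
\[
G(z)=\int_0^1e^{-iz\xi}\,dW(\xi).
\]
Convergence in law of holomorphic functions refers to uniform convergence on
compact sets. As usual, $\vartheta(t)$ is the argument of
$\pi^{-s/2}\Gamma(s/2)$ at $s=\frac12+it$.

\begin{theorem}\label{thm:clt}
For almost every $\alpha$, the pair $(G_{T,\alpha},G_{T,1-\alpha})$
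converges in law as $T\to\infty$ to a pair $(G_1,G_2)$ of independent copies
of $G$. So does the pair
$(e^{i\vartheta(t)}G_{T,\alpha},\,e^{i\vartheta(t)}G_{T,1-\alpha})$.
\end{theorem}

Taking $z=0$, we find that for almost every $\alpha$ and every rectangle
$\mathcal R\subset\mathbb C$,
\begin{equation}\label{eqn:HS}
\frac1T\operatorname{meas}\Big\{t\in[T,2T]:
\frac{\zeta(\frac12+it,\alpha)}{\sqrt{\log T}}\in\mathcal R\Big\}
\longrightarrow\frac1\pi\iint_{\mathcal R}e^{-x^2-y^2}\,dx\,dy.
\end{equation}
This is Conjecture~2 of Heap and Sahay~\cite{HS}, with the Gaussian
normalized to match the moments in their Conjecture~1. Their evidence was
the bound $O(T\log^2T)$ for the fourth moment, which they proved when
$\alpha$ has irrationality exponent less than~$3$. For $\zeta(s)$ it is the
logarithm which is Gaussian, by Selberg's central limit theorem.

The sums in the approximate functional equation have length $\sqrt T$, which
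puts the higher moments out of reach, so we do not use the method of
moments. Instead we use the fact that, as functions of $\alpha$, the terms
of one sum have frequency $n$ and the terms of the other have frequency
about $T/n$. Arrange the terms in blocks of increasing frequency. A small
change in $\alpha$ leaves the earlier blocks almost unchanged, while the next
block runs through many almost orthogonal functions of $t$. For most
$\alpha$, therefore, each block is almost orthogonal in $t$ to a given
bounded Lipschitz function of the earlier ones. With this martingale
property, four moments are enough. The exceptional set of $\alpha$ has
measure at most a negative power of $T$, and that allows us to fix $\alpha$
while $T\to\infty$.

Both theorems are proved in the next section. Section~\ref{sec:other} treats
sine series, derivatives, the zeros of $\zeta(s,\alpha)$ itself, and its
fourth moment.

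\section{Cosine series}

Write $L=\log T$ and $e(x)=e^{2\pi ix}$. Let $\E_T$ denote the average over
$t\in[T,2T]$, and let $\|\cdot\|_p$ be the corresponding norm. For integers
$n\ne0$, of either sign, put
\[
u_n=|n|^{-1/2}e(n\alpha)|n|^{-it},\qquad
v_n=|n|^{-1/2}|n+\alpha|^{-it}.
\]
We will often use the mean value theorem of Montgomery and
Vaughan~\cite{MV}: for any interval $I$, uniformly for $-1<\beta<1$,
\begin{equation}\label{eqn:MV}
\int_I\Big|\sum_{n\ge1}c_n(n+\beta)^{-it}\Big|^2dt
=\sum_{n\ge1}|c_n|^2\big(|I|+O(n)\big).
\end{equation}
To bound a sum of the $u_n$ or of the $v_n$, we apply it to the positive and
the negative $n$ separately.

The main step is the following estimate at a single height $T$.

\begin{proposition}\label{prop:main}
Given $M,\delta>0$ there are $c>0$ and $T_0$ such that the following holds
for $T\ge T_0$. Let $b_n,b_n'$ be complex numbers of modulus at most $M$,
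and let $\phi,\phi'$ be measurable functions of $t$ of modulus one, none of
them depending on $\alpha$. Put
\[
S=\frac1{\sqrt L}\Re\sum_{1\le|n|\le\sqrt T}
\big(\phi\,b_nu_n+\phi'\,b_n'v_n\big),\qquad
\sigma^2=\frac1{2L}\sum_{1\le|n|\le\sqrt T}\frac{|b_n|^2+|b_n'|^2}{|n|}.
\]
Then $|\E_Te^{iS}-e^{-\sigma^2/2}|\le\delta$ for all $\alpha\in(0,1)$
outside a set of measure at most~$T^{-c}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
In this proof the implied constants may depend on $\alpha$. For
$\frac14\le\Re s\le1$ and $T/2\le\Im s\le3T$ we have
$\zeta(s,\alpha)=\sum_{0\le n\le T}(n+\alpha)^{-s}+O(1)$;
see~\cite[Chapter~3]{LG}. By \eqref{eqn:MV}, $\E_T|G_{T,\alpha}(z)|^2$ is
bounded uniformly for $z$ in any compact set. Cauchy's formula and Montel's
theorem now show that the pairs in the theorem are tight. It remains to
identify the limit.

Let $\tau=\sqrt{t/2\pi}$ and
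$V(y)=\frac1{2\pi i}\int_{(1)}y^{-w}e^{w^2}\,dw/w$. The approximate
functional equation~\cite[Section~3]{HS} states that
$\zeta(\frac12+it,\alpha)=S_1+S_2+O(t^{-1/2})$, where
\begin{equation}\label{eqn:afe}
S_1=\sum_{n\ge0}\frac{V((n+\alpha)/\tau)}{(n+\alpha)^{1/2+it}},\qquad
S_2=e^{-2i\vartheta(t)}\sum_{n\ge1}\frac{e(-n\alpha)V(n/\tau)}{n^{1/2-it}}.
\end{equation}
Both $V(y)-\mathbf 1_{y\le1}$ and $yV'(y)$ are $O(\min(y,1/y)^2)$. Cover
$[T/2,3T]$ by intervals of length $\sqrt T$. On each of them we may replace
$\tau$ by a constant, with an error $O(T^{-1/4})$, and then use
\eqref{eqn:MV} to remove the weights. We obtain
\begin{equation}\label{eqn:sharp}
S_1=\sum_{1\le n\le\sqrt T}v_n+E_1,\qquad
S_2=e^{-2i\vartheta(t)}\sum_{1\le n\le\sqrt T}\overline{u_n}+E_2,
\end{equation}
where $E_1$ and $E_2$ have bounded mean square on $[T/2,3T]$. The
corresponding formulas for $\zeta(\frac12+it,1-\alpha)$ are the same, with
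the sums taken over $-\sqrt T\le n\le-1$.

Put $\xi_n=\log|n|/L$, and replace $t$ by $t+x/L$ with $x$ real and fixed.
This multiplies $v_n$ by $e^{-ix\xi_n}(1+O(1/L))$, where the error does not
depend on $t$. Since $2\vartheta'(t)=L+O(1)$, it multiplies
$e^{-2i\vartheta}\overline{u_n}$ by $e^{-ix(1-\xi_n)}(1+O(1/L))$, where the
error does not depend on~$n$.

Let $\psi$ be $1$ or $e^{i\vartheta(t)}$. Take finitely many
$x_k\in\mathbb Q$ and $c_k^\pm\in\mathbb Q(i)$, and set
$h_\pm(\xi)=\sum_kc_k^\pm e^{-ix_k\xi}$. By the above,
\begin{equation}\label{eqn:linear}
\Re\,\psi\sum_k\big(c_k^+G_{T,\alpha}(x_k)+c_k^-G_{T,1-\alpha}(x_k)\big)
\end{equation}
differs by $o(1)$ in mean square from the sum $S$ of
Proposition~\ref{prop:main} with
\[
\phi=\overline\psi e^{2i\vartheta},\qquad \phi'=\psi,\qquad
b_n=\overline{h_\pm(1-\xi_n)},\qquad b_n'=h_\pm(\xi_n),
\]
where $\pm$ is the sign of $n$. For this choice $\sigma^2$ tends to
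$\frac12\int_0^1(|h_+|^2+|h_-|^2)\,d\xi$, which is the variance of
$\Re\sum_k(c_k^+G_1(x_k)+c_k^-G_2(x_k))$.

Let $T_\nu=e^{\sqrt\nu}$, so that $\sum_\nu T_\nu^{-c}<\infty$ for every
$c>0$. Apply the proposition and the Borel--Cantelli lemma with
$\delta=1,\frac12,\frac13,\ldots$ to each of the countably many expressions
\eqref{eqn:linear}. For almost every $\alpha$, it follows that any limit law
along a subsequence of $T_\nu$ has the same joint distributions as
$(G_1,G_2)$ at rational points. These determine the law of a pair of entire
functions, so we have convergence along $T_\nu$.

Finally, suppose $T_\nu\le T<T_{\nu+1}$. Then $T/T_\nu\to1$, so the uniform
measures on $[T,2T]$ and $[T_\nu,2T_\nu]$ differ by $o(1)$ in total
variation, and $\log T/\log T_\nu\to1$. Hence the convergence holds along
all~$T$.
\end{proof}

We count zeros by averaging a local limit over the base point, as Angst and
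Poly~\cite{AP} did for random trigonometric polynomials. Only lower bounds
will be needed, because the total number of zeros is known.

Let $F$ be a centered Gaussian entire function whose law is invariant under
real translations, with $\E|F(z)|^2>0$ everywhere. Let $\mu(U)$ be the
expected number of its zeros in $(0,1)+iU$, and put $m(y)=\E\log|F(iy)|$. A
centered Gaussian vector $Y$ in the plane with $\E|Y|^2=1$ satisfies
$\E\big|\log|Y|\big|\ll1$, since one of its coordinates has variance at
least~$\frac12$. We may therefore take the expectation of the zero counting
measure $\frac1{2\pi}\Delta\log|F|$, and we get
\begin{equation}\label{eqn:density}
\mu=\frac{m''}{2\pi},\qquad m(y)=\tfrac12\log\E|F(iy)|^2+O(1),
\end{equation}
the derivative being taken in the sense of distributions; compare~\cite{EK}.

\begin{lemma}\label{lem:count}
Let $F$ be as above, with $\mu(\R)<\infty$. Let $f$ be holomorphic for
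$\Im s>0$, and suppose that $F_T(z)=c(t,T)f(\frac12+it+iz/L)$ converges in
law to $F$, where $c(t,T)\ne0$. Consider the zeros $\beta+i\gamma$ of $f$
with $T<\gamma\le2T$.

For each open set $U\subset\R$, at least $(\mu(U)-o(1))TL$ of them have
$(\frac12-\beta)L\in U$. If $F_T$ is real on the real axis, then at least
$(\mu(\{0\})-o(1))TL$ of them are simple and have $\beta=\frac12$.
\end{lemma}

\begin{proof}
Restricting $t$ to $[T,2T-1]$ does not affect the limit law. By Hurwitz's
theorem, the number of zeros in the open set $(0,1)+iU$ is lower
semicontinuous at every function other than~$0$. Its expectation for $F_T$
is therefore at least $\mu(U)-o(1)$. The zero $\beta+i\gamma$ corresponds to
$z=(\gamma-t)L+i(\frac12-\beta)L$, so it is counted for a set of $t$ of
measure at most $1/L$. This proves the first statement.

In the second case $F$ is a smooth stationary real Gaussian process on $\R$,
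so its real zeros are almost surely simple, by Bulinskaya's
lemma~\cite{AW}. Take a small disc centered at a simple real zero. Any
function close enough to $F$ has exactly one zero in the disc, and this zero
is real if the function is real on $\R$. So the same argument applies to the
number of simple zeros in the interval $(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
Let $\alpha$ satisfy Theorem~\ref{thm:clt}. By Hurwitz's formula
(see~\cite[Section~2]{N1}),
\begin{equation}\label{eqn:A}
\Lambda(s)=A(s)+A(1-s),\qquad
A(s)=\tfrac12\pi^{-s/2}\Gamma(s/2)\big(\zeta(s,\alpha)+\zeta(s,1-\alpha)\big).
\end{equation}
Let $s=\frac12+it+iz/L$ with $z$ bounded, and put
$r(t)=\pi^{-1/4}|\Gamma(\frac14+\frac{it}2)|$. Stirling's formula gives
\[
\pi^{-s/2}\Gamma(s/2)=r(t)e^{i\vartheta(t)}e^{iz/2}\big(1+O(1/L)\big).
\]
Also $A(1-s)$ is the complex conjugate of $A(\frac12+it+i\bar z/L)$. Hence
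$F_T(z)=\Lambda(s)/(r(t)\sqrt L)$ is real on the real axis, and by
Theorem~\ref{thm:clt} it converges in law to
\begin{equation}\label{eqn:F}
F(z)=H(z)+\overline{H(\bar z)},\qquad
H(z)=\tfrac12e^{iz/2}\big(G_1(z)+G_2(z)\big).
\end{equation}
This function has covariance
\begin{equation}\label{eqn:cov}
\E F(z)\overline{F(w)}=\int_{-1/2}^{1/2}e^{i\xi(z-\bar w)}\,d\xi .
\end{equation}
By the Kac--Rice formula~\cite{AW},
\[
\mu(\{0\})=\frac1\pi\Big(\int_{-1/2}^{1/2}\xi^2\,d\xi\Big)^{1/2}
=\frac1{2\pi\sqrt3}.
\]
By \eqref{eqn:density} the convex function $m$ satisfies $m(y)\sim|y|/2$ as
$y\to\pm\infty$, and so $\mu(\R)=1/2\pi$.

Apply Lemma~\ref{lem:count} with $U=\R\setminus\{0\}$. Between heights $T$
and $2T$ there are at least $(\frac1{\sqrt3}-o(1))\frac{TL}{2\pi}$ simple
zeros on the critical line, and at least
$(1-\frac1{\sqrt3}-o(1))\frac{TL}{2\pi}$ zeros off it. Since
$N(2T)-N(T)\sim\frac{TL}{2\pi}$, both bounds are asymptotic equalities, and
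the multiple zeros on the line contribute $o(TL)$. Summing over dyadic
ranges finishes the proof.
\end{proof}

The function $F$ in \eqref{eqn:cov} is also the local limit of random
trigonometric polynomials~\cite{IKM}. Its real zeros are almost surely
simple, so the argument with small discs in Lemma~\ref{lem:count} also gives
the following.

\begin{corollary}
For almost every $\alpha$, the point process
$\{(\gamma-t)\log T: \gamma\in\R,\ Q(\frac12+i\gamma)=0\}$ converges in law to the set of
real zeros of the stationary Gaussian process with covariance function
$\sin(x/2)/(x/2)$.
\end{corollary}

The limiting process has linear repulsion between neighboring
points~\cite{BBL}, whereas quadratic repulsion is conjectured for the zeros
of $\zeta(s)$. This difference between the two kinds of Dirichlet series was
anticipated in~\cite{FMS}.

\subsection{Proof of Proposition~\ref{prop:main}}
We cut $S$ into blocks separated by gaps and apply Lindeberg's telescoping
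argument. The use of gaps between frequencies as a substitute for
independence goes back to the central limit theorem of Salem and
Zygmund~\cite{SZ} for lacunary series. The difference here is that the gaps
are in the variable $\alpha$, while the average is over~$t$.

Let $J\ge9$ be a perfect square, and let $T$ be large in terms of $J$ and
$M$. Implied constants may depend on $M$. They depend on $J$ only where
indicated, and never on $\alpha$. Put
\[
\eps=J^{-2},\qquad \Omega_j=T^{j/(2J)},\qquad
I_j=[\Omega_{j-1}T^\eps,\ \Omega_jT^{-\eps}],
\]
and define
\begin{align*}
B_j&=\frac1{\sqrt L}\sum_{|n|\in I_j}b_nu_n,&
X_j&=\Re(\phi B_j)&&(1\le j\le J),\\
B_j&=\frac1{\sqrt L}\sum_{T/|n|\in I_j}b_n'v_n,&
X_j&=\Re(\phi' B_j)&&(J<j\le2J).
\end{align*}
We call these two ranges of $j$ the first and second half. Every $n$ which
occurs satisfies $T^\eps\le|n|\le T^{1/2-\eps}$.

Let $\sigma_j^2$ be the sum of $|b_n|^2/(L|n|)$, or of $|b_n'|^2/(L|n|)$,
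over the terms of $B_j$. Then $\sigma_j^2\ll1/J$. The sum of $1/|n|$ over
the omitted terms is $O(L/J)$, so by \eqref{eqn:MV},
\begin{equation}\label{eqn:omit}
\Big\|S-\sum_{j=1}^{2J}X_j\Big\|_2\ll J^{-1/2},\qquad
\sigma^2=\frac12\sum_{j=1}^{2J}\sigma_j^2+O(1/J).
\end{equation}

\begin{lemma}\label{lem:freq}
For $1\le j\le2J$ we have
\begin{equation}\label{eqn:lip}
\|B_j(\cdot,\alpha)-B_j(\cdot,\alpha')\|_2\ll\Omega_jT^{-\eps}|\alpha-\alpha'|.
\end{equation}
If $g\in L^2[T,2T]$ does not depend on $\alpha$, then
\begin{equation}\label{eqn:bessel}
\int_0^1|\E_T(gB_j)|^2\,d\alpha\ll\frac{\|g\|_2^2}{\Omega_{j-1}T^\eps}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_\alpha u_n=2\pi in\,u_n$ and
$\partial_\alpha v_n=-it\,v_n/(n+\alpha)$. So \eqref{eqn:MV} gives
$\|\partial_\alpha B_j\|_2\ll\Omega_jT^{-\eps}$ in both halves, and
\eqref{eqn:lip} follows.

Put $\hat g(x)=\E_T(g(t)e^{-itx})$. In the first half, Parseval's identity
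in $\alpha$ shows that the integral in \eqref{eqn:bessel} equals
\[
\frac1L\sum_{|n|\in I_j}\frac{|b_n|^2}{|n|}\,|\hat g(\log|n|)|^2 .
\]
Here $|n|\ge\Omega_{j-1}T^\eps$, and the dual form of \eqref{eqn:MV} gives
$\sum_{1\le n\le\sqrt T}|\hat g(\log n)|^2\ll\|g\|_2^2$.

In the second half $B_j$ has $O(R)$ terms, where
$R=T/(\Omega_{j-1}T^\eps)$. By the Cauchy--Schwarz inequality and
Plancherel's theorem, the integral is
\[
\ll R\sum_{n\in\Z}\int_0^1|\hat g(\log|n+\alpha|)|^2\frac{d\alpha}{|n+\alpha|}
=2R\int_\R|\hat g(x)|^2\,dx=\frac{4\pi R}T\,\|g\|_2^2 .
\qedhere
\]
\end{proof}

The martingale property follows from this lemma. Put
$g_j=\exp(i(X_1+\dots+X_j))$, with $g_0=1$, and
$D_j(\alpha)=\E_T(g_{j-1}X_j)$.

\begin{lemma}\label{lem:mart}
For $1\le j\le2J$ we have $\int_0^1|D_j(\alpha)|^2\,d\alpha\ll_JT^{-\eps}$.
\end{lemma}

\begin{proof}
Divide $(0,1)$ into $\lceil\Omega_{j-1}\rceil$ equal intervals. On one of
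them, with midpoint $\alpha_0$, put $g=g_{j-1}(\cdot,\alpha_0)$. By
\eqref{eqn:lip} for the blocks $B_1,\dots,B_{j-1}$, we have
$\|g_{j-1}(\cdot,\alpha)-g\|_2\ll_JT^{-\eps}$ throughout this interval.
Since $\|X_j\|_2\ll1$, we get
\[
|D_j(\alpha)|\le|\E_T(g\phi B_j)|+|\E_T(\bar g\phi B_j)|+O_J(T^{-\eps})
\]
there, with $\phi'$ in place of $\phi$ if $j>J$. By \eqref{eqn:bessel}, the
squares of the first two terms have integral
$O(\Omega_{j-1}^{-1}T^{-\eps})$, even over the whole of $(0,1)$. Now sum over
the intervals.
\end{proof}

The next lemma says that, within each half, the blocks have the second and
fourth moments of independent complex Gaussians. The calculation is related
to those in~\cite{HS}, but it is much easier because we may discard a set
of~$\alpha$. We write $\delta_{jk}$ for the Kronecker symbol.

\begin{lemma}\label{lem:four}
Let $j,k,l,m$ lie in the same half. As functions of $\alpha$, both
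\[
\E_T|B_j|^2-\sigma_j^2\qquad\text{and}\qquad
\E_T\big(B_jB_k\overline{B_lB_m}\big)
-(\delta_{jl}\delta_{km}+\delta_{jm}\delta_{kl})\sigma_j^2\sigma_k^2
\]
have norm $O_J(T^{-\eps/5})$ in $L^1(0,1)$.
\end{lemma}

\begin{proof}
Expand the fourth moment as a sum over $n_1,n_2,n_3,n_4$. Call a term
diagonal if $(n_3,n_4)$ is a permutation of $(n_1,n_2)$, signs included. The
diagonal terms give the stated main term, with an error $O(T^{-\eps})$ from
the case $n_1=n_2$. We must bound the other terms.

\smallskip
\emph{The first half.} Here $B_jB_k$ is an ordinary Dirichlet polynomial of
length at most $T^{1-2\eps}$, whose $n$th coefficient is
$O(d(n)/\sqrt n)$. By \eqref{eqn:MV} and polarization, we may discard the
terms with $|n_1n_2|\ne|n_3n_4|$ at a cost of $O(T^{-\eps})$. The remaining
non-diagonal terms form a trigonometric polynomial $\sum_hc_he(h\alpha)$,
where
\[
|c_h|\ll\sum\frac1{|n_1n_2|},
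\]
the sum being over the non-diagonal solutions of $|n_1n_2|=|n_3n_4|$ and
$n_1+n_2-n_3-n_4=h$. Each solution can be written as
\[
|n_1|=d_1d_2,\quad |n_2|=d_3d_4,\quad |n_3|=d_1d_3,\quad |n_4|=d_2d_4
\]
with positive integers $d_i\le T$, and has weight $1/(d_1d_2d_3d_4)$. Thus
$\sum_h|c_h|\ll L^4$.

We claim that $|c_h|\ll T^{-\eps/2}L^3$ for every $h$. If $n_1$ equals one
of $n_3,n_4$, then the other equals $-n_2$ and $h=2n_2$. These solutions
contribute $O(T^{-\eps}L)$. Otherwise, fix the signs of the $n_i$. As a
function of $d_1$ alone, $n_1+n_2-n_3-n_4$ is linear with nonzero slope
$(n_1-n_3)/d_1$. As a function of $d_2$ alone, it is linear with nonzero
slope $(n_1-n_4)/d_2$. So the larger of $d_1,d_2$, which is at least
$T^{\eps/2}$, is determined by $h$ and the other three $d_i$. Summing over
those three proves the claim.

Therefore $\sum_h|c_h|^2\ll T^{-\eps/2}L^7$, and Parseval's identity gives
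the required bound. Similarly $\E_T|B_j|^2-\sigma_j^2$ equals
$L^{-1}\sum_{|n|\in I_j}b_n\overline{b_{-n}}\,e(2n\alpha)/|n|+O(T^{-\eps})$,
which has norm $O(T^{-\eps/2})$ in $L^2(0,1)$.

\smallskip
\emph{The second half.} Put $x=|n_1+\alpha||n_2+\alpha|$ and
$x'=|n_3+\alpha||n_4+\alpha|$. On $(0,1)$ the difference $x-x'$ is a
polynomial $P(\alpha)=p_2\alpha^2+p_1\alpha+p_0$ with integer coefficients,
where
\[
|p_2|\le2,\qquad p_0=|n_1n_2|-|n_3n_4|.
\]
By unique factorization of polynomials, $P$ vanishes identically only for
diagonal terms. Since $x,x'\le4T^{1-2\eps}$ and
$|\log(x/x')|\ge|x-x'|/\max(x,x')$, we have
\[
|\E_T(x/x')^{-it}|\le\min\big(1,\eta/|P(\alpha)|\big),\qquad\eta=8T^{-2\eps}.
\]
We claim that, for non-diagonal terms,
\begin{equation}\label{eqn:small}
\int_0^1\min\big(1,\eta/|P(\alpha)|\big)\,d\alpha\ll\frac{\eta^{1/3}L}{1+|p_0|}.
\end{equation}
As $P$ is a nonzero integer polynomial of degree at most $2$, the inequality
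$|P|\le\eta^{2/3}$ holds only within $\eta^{1/3}$ of a complex root of $P$.
So the integral is $O(\eta^{1/3})$, which suffices if $|p_0|<20$. Suppose
that $|p_0|\ge20$. If $|P|\ge|p_0|/2$ on all of $(0,1)$ then
\eqref{eqn:small} is clear. If not, then $|p_1|\ge|p_0|/2-2$, so
$|P'|\ge|p_0|/5$ on $(0,1)$, and the integral is $O(\eta L/|p_0|)$. This
proves \eqref{eqn:small}.

Use $2|n_1n_2n_3n_4|^{-1/2}\le|n_1n_2|^{-1}+|n_3n_4|^{-1}$ and symmetry. The
non-diagonal terms then have total $L^1$ norm
\[
\ll\eta^{1/3}L\sum_{n_1,n_2}\frac1{|n_1n_2|}\sum_{n_3,n_4}\frac1{1+|p_0|},
\]
where now all the variables run over $1\le|n_i|\le\sqrt T$. For given
$n_1,n_2$, each value of $p_0$ comes from at most $T^{o(1)}$ pairs
$(n_3,n_4)$, by the divisor bound. So the total is at most
$T^{-2\eps/3+o(1)}$. The second moment is treated in the same way, with
$x=|n_1+\alpha|$, $x'=|n_3+\alpha|$ and $p_0=|n_1|-|n_3|$.
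\end{proof}

We can now prove the proposition. By Lemmas~\ref{lem:mart}
and~\ref{lem:four} and Markov's inequality, there is a set of measure
$O_J(T^{-\eps/10})$ outside which all the $D_j$, and all the differences in
Lemma~\ref{lem:four}, have modulus at most $T^{-\eps/10}$. Fix $\alpha$
outside this set. Then $\|X_j\|_4\ll J^{-1/2}$. For any set $\mathcal K$ of
indices in one half,
\[
\Big\|\sum_{j\in\mathcal K}\big(|B_j|^2-\sigma_j^2\big)\Big\|_2^2
=\sum_{j\in\mathcal K}\sigma_j^4+o(1),\qquad
\Big\|\sum_{j\in\mathcal K}B_j^2\Big\|_2^2
=2\sum_{j\in\mathcal K}\sigma_j^4+o(1).
\]
Put $Y_j=X_j^2-\frac12\sigma_j^2$. In the first half
$2Y_j=|B_j|^2-\sigma_j^2+\Re(\phi^2B_j^2)$, and in the second half the same
holds with $\phi'$. Hence
\begin{equation}\label{eqn:Y}
\Big\|\sum_{j\in\mathcal K}Y_j\Big\|_2\ll\frac{|\mathcal K|^{1/2}}J .
\end{equation}

Let $\rho_j=\exp(\frac14(\sigma_1^2+\dots+\sigma_j^2))$, so that
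$1\le\rho_j\ll1$. Taylor's theorem gives
\begin{align*}
\rho_jg_j-\rho_{j-1}g_{j-1}
&=\rho_jg_{j-1}\big(e^{iX_j}-e^{-\sigma_j^2/4}\big)\\
&=\rho_jg_{j-1}\big(iX_j-\tfrac12Y_j\big)+O\big(|X_j|^3+J^{-2}\big).
\end{align*}
Summing over $j$ and averaging over $t$,
\begin{equation}\label{eqn:tele}
\rho_{2J}\E_Tg_{2J}-1=i\sum_{j=1}^{2J}\rho_jD_j
-\frac12\sum_{j=1}^{2J}\E_T(\rho_jg_{j-1}Y_j)+O(J^{-1/2}).
\end{equation}
The first sum is $o(1)$. To bound the second, divide each half into
$\sqrt J$ runs of $\sqrt J$ consecutive indices. Let $\mathcal K$ be one
run, with first element $k$. For $j\in\mathcal K$, \eqref{eqn:MV} gives
\[
\|\rho_jg_{j-1}-\rho_kg_{k-1}\|_2
\ll\|B_k+\dots+B_{j-1}\|_2+J^{-1/2}\ll J^{-1/4}.
\]
So by \eqref{eqn:Y},
\[
\Big|\sum_{j\in\mathcal K}\E_T(\rho_jg_{j-1}Y_j)\Big|
\ll\Big\|\sum_{j\in\mathcal K}Y_j\Big\|_2
+J^{-1/4}\sum_{j\in\mathcal K}\|Y_j\|_2\ll J^{-3/4}.
\]
There are $2\sqrt J$ runs, so the right side of \eqref{eqn:tele} is
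$O(J^{-1/4})$. Together with \eqref{eqn:omit} this shows that
\[
\E_Te^{iS}=e^{-\sigma^2/2}+O(J^{-1/4}).
\]
Choose $J$ large in terms of $M$ and $\delta$, and take $c=\eps/11$. \qed

\section{Sine series and other cases}\label{sec:other}

The law of the function $H$ in \eqref{eqn:F} is unchanged if we multiply it
by a constant of modulus one, or replace $G_2$ by $-G_2$. So the proof of
Theorem~\ref{thm:zeros} also applies to the odd series
\[
\sum_{n=1}^\infty\frac{\sin(2\pi n\alpha)}{n^s}
+\frac12\sum_{n\in\Z}\frac{\operatorname{sgn}(n+\alpha)}{|n+\alpha|^s}.
\]
In \eqref{eqn:A} one uses $\Gamma(\frac{s+1}2)$ and
$\zeta(s,\alpha)-\zeta(s,1-\alpha)$, and $\vartheta$ becomes
$\vartheta+\frac\pi4+o(1)$.

Differentiation moves zeros onto the critical line. For the $k$th derivative
of Riemann's $\xi$-function, Conrey~\cite{C} showed that the proportion on
the line is $1-O(k^{-2})$. For $\Lambda$ the approach to $1$ is slower, and
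the proportion is the one found by Farmer and Yerrington~\cite{FY} for
derivatives of random trigonometric polynomials.

\begin{corollary}
For almost every $\alpha$ and every $k\ge0$, the proportion of the zeros of
$\Lambda^{(k)}$ with $T<\Im s\le2T$ which lie on the critical line tends to
\[
\sqrt{\frac{2k+1}{2k+3}}.
\]
\end{corollary}

\begin{proof}
We may assume that $\alpha<\frac12$. If $\Re s$ and $\Im s$ exceed a
suitable constant, then the ratio of $\Lambda^{(k)}(s)$ to
$\frac12\pi^{-s/2}\Gamma(s/2)(\frac12\log s)^k\alpha^{-s}$ is within
$\frac12$ of~$1$. Also $\Lambda^{(k)}(s)=(-1)^k\Lambda^{(k)}(1-s)$. The
usual proof of the Riemann--von Mangoldt formula therefore gives
$(1+o(1))TL/2\pi$ zeros in the range.

The functions $F_T^{(k)}$ converge in law to $F^{(k)}$, whose covariance is
\eqref{eqn:cov} with an extra factor $\xi^{2k}$ in the integrand. Again
$\mu(\R)=1/2\pi$, and the Kac--Rice formula gives
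$2\pi\mu(\{0\})=\sqrt{(2k+1)/(2k+3)}$. Apply Lemma~\ref{lem:count} as
before.
\end{proof}

The Hurwitz zeta function has no symmetry about the critical line, and it
behaves like a random algebraic polynomial. The law in the next statement is
the one which Shepp and Vanderbei~\cite{SV} found for the distance of the
roots of such a polynomial from the unit circle.

\begin{corollary}
For almost every $\alpha$ and every real $v$, the proportion of the zeros
$\beta+i\gamma$ of $\zeta(s,\alpha)$ with $T<\gamma\le2T$ which satisfy
$\beta>\frac12+v/\log T$ tends to
\[
\frac1{2v}-\frac1{e^{2v}-1},
\]
where the value at $v=0$ is $\frac12$.
\end{corollary}

\begin{proof}
There are $(1+o(1))TL/2\pi$ zeros in the range~\cite[Chapter~8]{LG}. Since
$G(iy)$ is a rotationally symmetric Gaussian, for $G$ we have
$m(y)=\frac12\log\int_0^1e^{2y\xi}\,d\xi$ plus a constant. So $\mu$ has no
atoms, $\mu(\R)=1/2\pi$, and $2\pi\mu((-\infty,-v))=m'(-v)$ is the stated
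quantity. Apply Lemma~\ref{lem:count} with $U=(-\infty,-v)$ and with
$U=(-v,\infty)$.
\end{proof}

Finally, we obtain the fourth moment predicted by Conjecture~1 of~\cite{HS},
for almost every~$\alpha$.

\begin{corollary}
For almost every $\alpha$ and every real $k$ with $0\le k\le2$,
\[
\int_T^{2T}|\zeta(\tfrac12+it,\alpha)|^{2k}\,dt\sim\Gamma(k+1)\,T(\log T)^k.
\]
\end{corollary}

\begin{proof}
Let $S_1,S_2$ be as in \eqref{eqn:afe}. Heap and
Sahay~\cite[Section~4]{HS} prove that if $\alpha$ is irrational with
irrationality exponent less than $3$, as almost every $\alpha$ is, then
\[
\int|S_i|^4\,\Phi(t/T)\,dt=\Big(\frac12\int\Phi+o(1)\Big)TL^2\qquad(i=1,2)
\]
for each fixed smooth $\Phi\ge0$ supported in $[\frac12,\frac52]$. Hence
$\E_T|S_i|^4\sim\frac12L^2$.

Now use \eqref{eqn:sharp} and Proposition~\ref{prop:main} with all the
$b_n$, or all the $b_n'$, equal to zero. The proof of Theorem~\ref{thm:clt}
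shows that for almost every $\alpha$ each $S_i/\sqrt L$ converges in law to
a complex Gaussian of variance $\frac12$, whose fourth absolute moment is
$\frac12$. Convergence in law and convergence of this moment imply that
$|S_i|^4/L^2$ is uniformly integrable. Then so is
$|\zeta(\frac12+it,\alpha)|^4/L^2$, and the result follows from
\eqref{eqn:HS}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} L. Alp\"oge and R. Furman, \emph{More than two thirds of the
zeta zeros are simple and on the critical line}, arXiv:2608.13637.

\bibitem{AP} J. Angst and G. Poly, \emph{Variations on Salem--Zygmund
results for random trigonometric polynomials: application to almost sure
nodal asymptotics}, Electron. J. Probab. \textbf{26} (2021).

\bibitem{AW} J.-M. Aza\"is and M. Wschebor, \emph{Level sets and extrema of
random processes and fields}, Wiley, 2009.

\bibitem{BBL} E. Bogomolny, O. Bohigas and P. Leboeuf, \emph{Quantum chaotic
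dynamics and random polynomials}, J. Stat. Phys. \textbf{85} (1996),
639--679.

\bibitem{BH} E. Bombieri and D. A. Hejhal, \emph{On the distribution of
zeros of linear combinations of Euler products}, Duke Math. J. \textbf{80}
(1995), 821--862.

\bibitem{C} J. B. Conrey, \emph{Zeros of derivatives of Riemann's
$\xi$-function on the critical line}, J. Number Theory \textbf{16} (1983),
49--74.

\bibitem{CFI} J. B. Conrey, D. W. Farmer and \"O. Imamo\u glu,
\emph{Palindromic random trigonometric polynomials}, arXiv:0812.1752.

\bibitem{D} J. E. A. Dunnage, \emph{The number of real zeros of a random
trigonometric polynomial}, Proc. London Math. Soc. (3) \textbf{16} (1966),
53--84.

\bibitem{EK} A. Edelman and E. Kostlan, \emph{How many zeros of a random
polynomial are real?}, Bull. Amer. Math. Soc. \textbf{32} (1995), 1--37.

\bibitem{FMS} D. W. Farmer, F. Mezzadri and N. C. Snaith, \emph{Random
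polynomials, random matrices and $L$-functions}, arXiv:math-ph/0509044.

\bibitem{FY} D. W. Farmer and M. Yerrington, \emph{Crystallization of random
trigonometric polynomials}, J. Stat. Phys. \textbf{123} (2006), 1219--1230.

\bibitem{HS} W. Heap and A. Sahay, \emph{The fourth moment of the Hurwitz
zeta function}, arXiv:2405.10888.

\bibitem{IKM} A. Iksanov, Z. Kabluchko and A. Marynych, \emph{Local
universality for real roots of random trigonometric polynomials}, Electron.
J. Probab. \textbf{21} (2016).

\bibitem{LG} A. Laurin\v cikas and R. Garunk\v stis, \emph{The Lerch
zeta-function}, Kluwer, 2002.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's
inequality}, J. London Math. Soc. (2) \textbf{8} (1974), 73--82.

\bibitem{N1} T. Nakamura, \emph{Functional equation and zeros on the
critical line of the quadrilateral zeta function}, arXiv:1910.09837.

\bibitem{N2} T. Nakamura, \emph{On Lerch's formula and zeros of the
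quadrilateral zeta function}, arXiv:2001.01981.

\bibitem{SZ} R. Salem and A. Zygmund, \emph{On lacunary trigonometric
series}, Proc. Nat. Acad. Sci. U.S.A. \textbf{33} (1947), 333--338.

\bibitem{S} A. Selberg, \emph{Linear combinations of $L$-functions and zeros
on the critical line}, lecture notes, 1998.

\bibitem{SV} L. A. Shepp and R. J. Vanderbei, \emph{The complex zeros of
random polynomials}, Trans. Amer. Math. Soc. \textbf{347} (1995),
4365--4384.

\end{thebibliography}

\end{document}
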